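\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{ques}[lemma]{Question}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}\,}
\newcommand{\ehz}{c_{_{\rm EHZ}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{A Sublinear Bound for the Ratio of Symplectic Capacities of Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gluskin and Ostrover showed that the Ekeland--Hofer--Zehnder capacity and the cylindrical capacity are equivalent on centrally symmetric convex bodies. We consider arbitrary convex bodies in $\R^{2n}$ and all normalized symplectic capacities, including the Gromov width, and prove that any two of them differ by a factor of at most $Cn^{2/3}\log^4(2n)$. If the projection of the body along some Lagrangian subspace is centrally symmetric, then its Gromov width and its Ekeland--Hofer--Zehnder capacity are equivalent up to an absolute constant.
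\end{abstract}

\section{Introduction}

Let $\R^{2n}=\R^n_q\times\R^n_p$ carry the symplectic form $\omega=dq\wedge dp$, the standard inner product, and the standard complex structure $J$. A normalized symplectic capacity assigns to subsets of $\R^{2n}$ numbers in $[0,\infty]$. It is monotone under symplectic embeddings, is homogeneous of degree two under dilations, and equals $\pi r^2$ both on the ball $B^{2n}(r)$ and on the cylinder $Z^{2n}(r)=B^2(r)\times\R^{2n-2}$. By Gromov's non-squeezing theorem~\cite{Gr}, two examples are the Gromov width and the cylindrical capacity,
$$\underline c(U)=\sup\{\pi r^2 : B^{2n}(r)\stackrel{\rm s}\hookrightarrow U\},\qquad \overline c(U)=\inf\{\pi r^2 : U\stackrel{\rm s}\hookrightarrow Z^{2n}(r)\},$$
and every normalized capacity lies between them. A third example, on convex bodies, is the Ekeland--Hofer--Zehnder capacity $\ehz$. For a smooth body it is the least action of a closed characteristic on the boundary (see~\cite{HZ}).

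The conjecture that all normalized capacities agree on convex bodies was disproved by Haim-Kislev and Ostrover~\cite{HKO}. Its asymptotic version, Question~1.3 of~\cite{GO}, is not affected by their example.

\begin{ques}\label{ques}
Is the ratio $\overline c(K)/\underline c(K)$ bounded by an absolute constant, over all $n$ and all convex bodies $K\subset\R^{2n}$?
\end{ques}

Viterbo~\cite{V} deduced from John's theorem that this ratio is at most $4n^2$. For a centrally symmetric body $K$, put $\|J\|_K=\sup_{u,v\in K^\circ}\ip{Ju}{v}$. The main theorem of Gluskin and Ostrover~\cite{GO} states that
\begin{equation}\label{GO}
\frac1{\|J\|_K}\le \ehz(K)\le\overline c(K)\le\frac4{\|J\|_K}.
\end{equation}
Akopyan and Karasev~\cite{AK} replaced the leftmost numerator by $2+1/n$. These results assume central symmetry, and they give no lower bound for the Gromov width.

Two recent advances are relevant here. In~\cite{OAI} it is shown that the Lagrangian product of a symmetric convex body and its polar has Gromov width $4$. Bizeul and Klartag~\cite{BK} proved a polylogarithmic $MM^*$-estimate for non-symmetric bodies, and applied it, among other things, to linear symplectic geometry. However, we know of no bound $o(n)$ for the ratio in Question~\ref{ques} that is valid for all convex bodies. Our main result provides one.

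\begin{theorem}\label{thm-weak}
There is an absolute constant $C$ such that for every convex body $K$ in $\R^{2n}$,
$$\overline c(K)\le Cn^{2/3}\log^4(2n)\,\underline c(K).$$
\end{theorem}

As in~(\ref{GO}), the capacities can be compared with an explicit linear quantity, which is now attached to the difference body $K-K$. Theorem~\ref{thm-weak} is contained in the following statement.

\begin{theorem}\label{thm-main}
For every convex body $K$ in $\R^{2n}$,
\begin{equation}\label{main-ehz}
\ehz(K)\le Cn^{2/3}\log^{8/3}(2n)\,\underline c(K),
\end{equation}
and
\begin{equation}\label{main-J}
\frac{1}{Cn^{2/3}\log^4(2n)\,\|J\|_{K-K}}\le\underline c(K)\le\overline c(K)\le\frac1{\|J\|_{K-K}}.
\end{equation}
\end{theorem}

\begin{remark}{\rm
The lower bound in~(\ref{main-J}) cannot be obtained from affine embeddings of balls. Let $K$ be the part of the unit ball in which all $2n$ coordinates are non-negative. Then $K-K$ contains the unit ball, so $\|J\|_{K-K}\le1$. On the other hand, if an affine symplectic image of $B^{2n}(r)$ with center $(q,p)$ lies in $K$, then $q_jp_j\ge r^2$ for every $j$, and hence $r^2\le 1/(2n)$.
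}\end{remark}

The first step of the proof also gives a dimension-free estimate, under a hypothesis much weaker than central symmetry.

\begin{theorem}\label{thm-shadow}
Let $K\subset\R^{2n}$ be a convex body whose projection along some Lagrangian subspace has a center of symmetry. Then $\ehz(K)\le 24\,\underline c(K)$.
\end{theorem}

\begin{remark}{\rm
The hypothesis holds for every Lagrangian product with one centrally symmetric factor. It holds for every body invariant under a linear anti-symplectic involution, as one sees by projecting along the fixed subspace. It also holds for every centrally symmetric body. In the last case, Theorem~\ref{thm-shadow} together with~\cite{GO,AK} gives $\overline c(K)\le48\,\underline c(K)$, so the equivalence in~(\ref{GO}) extends to all normalized capacities.
}\end{remark}

We do not settle Question~\ref{ques} for general convex bodies, and we do not claim that the exponent $2/3$ is optimal.

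In Section~\ref{sec-shadow} we bound the Gromov width from below by an isoperimetric constant for paths whose endpoints lie on a fixed Lagrangian subspace. The embedding is a variant of the holomorphic construction of~\cite{OAI}, followed by a shear that comes from a Hamilton--Jacobi argument. Section~\ref{sec-general} contains the main work. There we show that, for a suitable random Lagrangian subspace and a suitable position of the origin, this constant is at least $n^{-2/3}\ehz(K)$ up to logarithms. Section~\ref{sec-linear} compares $\ehz(K)$ with $1/\|J\|_{K-K}$.

\medskip\noindent{\bf Notations:} A convex body is a compact convex set with non-empty interior. We write $h_K$ for the support function of $K$, $K^\circ=\{h_K\le1\}$ for its polar, and $|\cdot|$ for the Euclidean norm. The projection $(q,p)\mapsto p$ is denoted by $\Pi$, and $G$ is a standard Gaussian vector of the appropriate dimension. The letter $C$ stands for an absolute constant whose value may change from line to line.

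\section{Proof of Theorem~\ref{thm-shadow}}\label{sec-shadow}

Let $K\subset\R^{2n}$ be a convex body with the origin in its interior, and let $P=\Pi K$, so that $h_P(g)=h_K(0,g)$. All paths below are piecewise linear. For a path $\Xi=(\eta,r):[0,1]\to\R^n\times\R^n$ set
$$\ell_K(\Xi)=\int_0^1h_K(\dot\Xi)\,dt,\qquad A(\Xi)=\int_0^1\ip{\eta}{\dot r}\,dt.$$
Both quantities are unchanged when the component $r$ is translated. We use Clarke's dual action principle (\cite{Cl}; see also~\cite[Section~1.5]{HZ} and~\cite{AO}) in the form
\begin{equation}\label{clarke}
\frac1{4\ehz(K)}=\sup\Big\{\frac{|A(\Xi)|}{\ell_K(\Xi)^2} : \Xi \text{ is closed and non-constant}\Big\}.
\end{equation}
The absolute value is harmless here. Indeed, the path $t\mapsto\Xi(1)-\Xi(1-t)$ has the same length as $\Xi$ and the opposite action.

\begin{definition}
A path $\Xi=(\eta,r)$ is admissible if $\Xi(0)=0$ and $\eta(1)=0$. In this case we write $g(\Xi)=r(1)$. We denote by $a(K)$ the largest number $a$ such that $a|A(\Xi)|\le\ell_K(\Xi)^2$ for all admissible paths $\Xi$.
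\end{definition}

Unlike a capacity, $a(K)$ depends on the position of $K$. The quantities $\ell_K$, $A$ and $g$ are additive under concatenation of admissible paths. The reversal $t\mapsto\Xi(1)-\Xi(1-t)$ of an admissible path preserves $\ell_K$ and $g$, and changes the sign of $A$. Closing an admissible path by a straight segment does not change its action. Hence~(\ref{clarke}) and the subadditivity of $h_K$ give
\begin{equation}\label{closing}
4\ehz(K)\,|A(\Xi)|\le\big(\ell_K(\Xi)+h_P(-g(\Xi))\big)^2,\qquad h_P(g(\Xi))\le\ell_K(\Xi).
\end{equation}
In particular $a(K)>0$. The goal of this section is the following estimate.

\begin{proposition}\label{prop-chord}
If $0\in{\rm int}\,K$, then $\underline c(K)\ge a(K)/24$.
\end{proposition}

We begin with Lagrangian products. For a convex body $S\subset\R^n$ with $0\in{\rm int}\,S$, put $S^\sharp=S^\circ\cap(-S^\circ)$.

\begin{lemma}\label{lem-product}
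One has $\underline c(S\times S^\sharp)\ge2$.
\end{lemma}

The proof follows the scheme of~\cite{OAI}, with the conformal map used there replaced by $1-e^\zeta$. This choice makes all the coefficients in~(\ref{Psi}) below non-negative, so that $S$ need not be symmetric. We quote the following result from~\cite[Section~2]{OAI}. It is proved there by smoothing a logarithmic pole and applying Moser's method.

\begin{lemma}[\cite{OAI}]\label{lem-OAI}
Let $\Omega\subset{\mathbb C}^n$ be an open set containing $0$, and let $F:\Omega\to{\mathbb C}^m$ be holomorphic. Assume that $F^{-1}(0)=\{0\}$, that $|F(z)|=O(|z|^k)$ near $0$ for an integer $k\ge1$, and that $\{|F|\le s\}$ is compact in $\Omega$ for all $s<1$. Then $\{|F|<1\}$, with the form $\frac i2\partial\bar\partial(|z|^2+|F|^2)$, contains a symplectic ball of any capacity less than $\pi k$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem-product}}]
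Fix $0<\varepsilon<1/2$, and choose $b_1,\dots,b_m\in S$ whose convex hull contains $(1-\varepsilon)S$. For $z=x+iy\in{\mathbb C}^n$ write $s_j=\ip{b_j}{x}$ and $t_j=\ip{b_j}{y}$. Set
$$\Omega=\{z:|t_j|<\pi/2\text{ for all }j\},\qquad F_j(z)=(1-e^{s_j+it_j})^k.$$
Since the $b_j$ span $\R^n$, the hypotheses of Lemma~\ref{lem-OAI} hold. Denote the symplectic form in that lemma by $\omega_k$.

On $V=\{|F|<1\}$ one has $e^{s_j}<2\cos t_j$ for all $j$. In particular $s_j<\log 2$ for all $j$, which confines $x$ to a bounded set independent of $k$. It follows that $\cos t_j\ge\delta$ on $V$, where $\delta>0$ does not depend on $k$.

Let $W(u,t)=|1-ue^{it}|^2=1-u(2\cos t-u)$, and define
\begin{equation}\label{Psi}
\Phi(s,t)=\int_0^{e^s}kW(u,t)^{k-1}u\,du,\qquad \Psi(z)=\Big(\frac xk+\sum_j\Phi(s_j,t_j)\,b_j,\ y\Big).
\end{equation}
Since $\frac i2\partial\bar\partial|F_j|^2=k\,\partial_s\Phi(s_j,t_j)\,ds_j\wedge dt_j$, we have $\Psi^*\omega=\omega_k/k$. Moreover $\partial_s\Phi\ge0$, so for fixed $y$ the first component of $\Psi$ is the gradient of a strictly convex function of $x\in\R^n$. Thus $\Psi$ is injective, and $\Psi(V)$ contains symplectic balls of all capacities less than $\pi$.

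It remains to locate $\Psi(V)$. Suppose that $\kappa=\cos t\ge\delta$ and $e^s<2\kappa$, and split the integral defining $\Phi$ into three ranges.
\begin{itemize}
\item For $u\le\kappa$ one has $W\le1-\delta u$. This range contributes at most $k(k-1)^{-2}\delta^{-2}$.
\item For $\kappa\le u\le(2-\varepsilon)\kappa$ one has $W\le1-\varepsilon\delta^2$. This range contributes at most $2k(1-\varepsilon\delta^2)^{k-1}$.
\item For $(2-\varepsilon)\kappa\le u<2\kappa$ one has $\partial_uW=2(u-\kappa)\ge(1-\varepsilon)u$. This range contributes at most $W(e^s,t)^k/(1-\varepsilon)$.
\end{itemize}
Consequently $\sum_j\Phi(s_j,t_j)\le|F|^2/(1-\varepsilon)+o(1)$, uniformly on $V$ as $k\to\infty$. Since $\Phi\ge0$ and $0\in{\rm int}\,S$, we obtain for large $k$ that
$$\Psi(V)\subset(1+2\varepsilon)S\times\frac{\pi}{2(1-\varepsilon)}S^\sharp.$$
Multiplying one factor of a Lagrangian product by $\lambda>0$ multiplies its Gromov width by $\lambda$. The lemma follows by letting $\varepsilon\to0$.
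\end{proof}

For the rest of this section let
$$a=a(K),\qquad S=\{q:(q,0)\in K\},\qquad T=\frac a{12}\,S^\sharp.$$
The next lemma improves the quadratic inequality defining $a(K)$ to a linear one, for paths that stay over $T$.

\begin{lemma}\label{lem-linear}
If $\Xi=(\eta,r)$ is admissible and $\eta([0,1])\subset T$, then $A(\Xi)\le\ell_K(\Xi)$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem-linear}}]
If $\ell_K(\Xi)\le a$, the claim follows from the definition of $a$. Otherwise, cut $\Xi$ into $k$ arcs of equal length $\lambda\in[a/4,a/2]$, and let $p_1,\dots,p_{k-1}\in T$ be the values of $\eta$ at the cuts.

By the Hahn--Banach theorem, $h_S(u)=\min_vh_K(u,v)$. So there are vectors $\xi_j^\pm=(\pm p_j,v_j^\pm)$ with $h_K(\xi_j^\pm)\le a/12$. At the $j$-th cut, append a segment with increment $\xi_j^-$ to the preceding arc, and prepend a segment with increment $\xi_j^+$ to the following arc. After translating their $r$-components, we obtain admissible paths $\Xi_1,\dots,\Xi_k$, each of length at most $\lambda+a/6$.

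Let $\Sigma_j$ be the admissible path with increments $\xi_j^+$ and $\xi_j^-$. Its length is at most $a/6$, and $A(\Xi)=\sum_iA(\Xi_i)-\sum_jA(\Sigma_j)$. Therefore
$$A(\Xi)\le\frac ka\Big(\big(\lambda+\tfrac a6\big)^2+\big(\tfrac a6\big)^2\Big)\le k\lambda=\ell_K(\Xi).$$
By convexity in $\lambda$, it suffices to check the second inequality at $\lambda=a/4$ and $\lambda=a/2$, where it holds.
\end{proof}

We now convert this inequality into a Lagrangian graph inside $K$, by the argument familiar from the theory of Ma\~n\'e's critical value~\cite{CIPP}.

\begin{proof}[{\bf Proof of Proposition~\ref{prop-chord}}]
For $p\in T$ define
$$f(p)=\inf\{\ell_K(\Xi)-A(\Xi):\ \Xi(0)=0,\ \eta([0,1])\subset T,\ \eta(1)=p\}.$$
Appending a segment with increment $(u,0)$ does not change the action. Thus Lemma~\ref{lem-linear} gives $f(p)\ge-h_K(-p,0)$, and moreover $f(p')\le f(p)+h_K(p'-p,0)$. So $f$ is finite and Lipschitz.

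For $p\in{\rm int}\,T$ and small $t>0$, appending a segment with increment $t(u,v)$ shows that
$$f(p+tu)-f(p)\le t\,h_K(u,v)-t\ip pv-\tfrac12t^2\ip uv.$$
At a point of differentiability of $f$ we conclude that $\ip{\nabla f(p)}u+\ip pv\le h_K(u,v)$ for all $(u,v)$. This means that $(\nabla f(p),p)\in K$.

Fix $\theta<1$. As $K$ is convex, convolution with an even mollifier of small support yields a smooth function $\tilde f$ such that $(\nabla\tilde f(p),p)\in K$ for all $p$ in a neighborhood of $\theta T$. The symplectic shear
$$(q,p)\mapsto\big(q+\tfrac12\nabla\tilde f(2p),\,p\big)=\tfrac12(2q,0)+\tfrac12\big(\nabla\tilde f(2p),2p\big)$$
then embeds $\frac12S\times\frac\theta2T$ into $K$. By Lemma~\ref{lem-product}, $\underline c(K)\ge\frac\theta4\cdot\frac a{12}\cdot2$. Letting $\theta\to1$ completes the proof.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm-shadow}}]
After an affine symplectic change of coordinates, we may assume that $P=-P$ and $0\in{\rm int}\,K$. Then~(\ref{closing}) gives $a(K)\ge\ehz(K)$, and Proposition~\ref{prop-chord} applies.
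\end{proof}

\section{Arbitrary Convex Bodies}\label{sec-general}

In this section we prove~(\ref{main-ehz}). In view of Proposition~\ref{prop-chord}, it is enough to establish the following.

\begin{proposition}\label{prop-position}
Every convex body $K\subset\R^{2n}$ has an affine symplectic image $K'$ with $0\in{\rm int}\,K'$ and
$$a(K')\ge\frac{\ehz(K)}{Cn^{2/3}\log^{8/3}(2n)}.$$
\end{proposition}

The difficulty is that the closing cost $h_P(-g)$ in~(\ref{closing}) may be far larger than the length of the path. We shall instead concatenate $N$ paths whose endpoints nearly cancel, which loses a factor $N$. Carath\'eodory's theorem would give $N$ of order $n$. The next two lemmas show that for a well chosen Lagrangian projection, far fewer paths are enough.

We need three standard tools (see~\cite{AGM} for the first two). First, if $\varphi$ is convex and positively homogeneous and $R$ is a linear map, then Jensen's inequality gives
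\begin{equation}\label{gauss}
\E\varphi(RG)\le\|R\|\,\E\varphi(G).
\end{equation}
Second, by Sudakov's inequality, a compact subset $Y$ of a Euclidean space can be covered by $2^m$ balls of radius $C\,\E h_Y(G)/\sqrt m$. The third tool is the estimate of Bizeul--Klartag and E.~Milman (\cite[Section~1.2]{BK}, \cite{Mil}): a convex body $K_1\subset\R^{2n}$ in isotropic position satisfies
\begin{equation}\label{MM}
\E h_{K_1}(G)\cdot\E h_{K_1^\circ}(G)\le Cn\log^3(2n).
\end{equation}
The refinement of~(\ref{MM}) in~\cite{Biz} would affect only the logarithmic factors in our results.

For $g\in\R^n$ and a fixed integer $d$, let $g''$ be the vector obtained from $g$ by setting its first $\min(d,n)$ coordinates to zero.

\begin{lemma}\label{lem-projection}
Let $d\ge2$. Every convex body in $\R^{2n}$ has an affine symplectic image $K$, with $0\in{\rm int}\,K$, whose projection $P=\Pi K$ satisfies
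\begin{equation}\label{rho-w}
|g''|\le\rho\ \text{ for all }g\in P^\circ,\qquad \E h_P(G)\le w,
\end{equation}
for some numbers $\rho,w>0$ with $\rho w\le Cn\log^4(2n)/\sqrt d$.
\end{lemma}

This is a Lagrangian version of Milman's low $M^*$-estimate. The symplectic eigenvalues of the inertia ellipsoid may be very far apart, so the Haar measure on the Lagrangian Grassmannian is not adapted to the body. We use a triangular random matrix instead. Williamson's normal form was combined with special positions of convex bodies already in~\cite{AMO}.

\begin{proof}[{\bf Proof of Lemma~\ref{lem-projection}}]
Apply Williamson's theorem~\cite{W} to the covariance matrix of the body. After an affine symplectic map, the body has the form $DK_1$, where $K_1$ is isotropic,
$$D(q,p)=(\nu^{1/2}q,\nu^{1/2}p),\qquad \nu={\rm diag}(\nu_1,\dots,\nu_n),\qquad \nu_1\ge\dots\ge\nu_n>0.$$
Let $B$ be an $n\times n$ matrix such that $\nu^{-1}B$ is symmetric. Then the components of the surjection
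$$L(q,p)=\nu^{-1/2}q+B^T\nu^{-1/2}p$$
Poisson commute, so $L=\Pi\circ\Theta$ for some linear symplectic map $\Theta$. For $K=\Theta DK_1$ we have
\begin{equation}\label{hP}
h_P(g)=h_{K_1}(g,Bg).
\end{equation}

We choose $B$ at random. Let $m$ run over those of the numbers $d,2d,4d,\dots$ that are less than $n$, and put $I_m=\{m+1,\dots,\min(2m,n)\}$. Let $U_m$ be independent random matrices, where $U_m$ is a Haar distributed isometric embedding of $\R^{I_m}$ into $\R^m=\R^{\{1,\dots,m\}}$, extended by zero on the other coordinates. Set
$$U_m'=\nu\,U_m^T\nu^{-1},\qquad B=\sum_m(U_m+U_m'),\qquad B_m=B-U_m-U_m'.$$
Then $\nu^{-1}B$ is symmetric. The range of $U_m'$ lies in $\R^{I_m}$, and the ordering of the $\nu_j$ gives $\|U_m'\|\le\nu_{m+1}/\nu_m\le1$. Since the sets $I_m$ are disjoint and there are at most $\log_2n$ of them, the norms of $B$ and $B_m$ are at most $C\Lambda$, where $\Lambda=\sqrt{\log(2n)}$. By~(\ref{gauss}) and~(\ref{hP}), we may therefore take $w=C\Lambda\,\E h_{K_1}(G)$.

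Now fix $m$ and condition on all the matrices other than $U_m$. The linear map
$$R_m(g,x)=\big((x-B_mg)|_{\{1,\dots,m\}},\ g|_{I_m}\big)$$
is then fixed, and its norm is at most $C\Lambda$. By~(\ref{gauss}) and Sudakov's inequality, $R_mK_1^\circ$ is covered by $2^m$ balls of radius
$$r_m=C\Lambda\,\E h_{K_1^\circ}(G)/\sqrt m.$$
Let $(x_0,y_0)$ be the center of one of these balls, and suppose that $|y_0|\ge64r_m$. The vector $U_my_0$ is uniformly distributed on the sphere of radius $|y_0|$ in $\R^m$. The points of this sphere within distance $2r_m$ of $x_0$ lie in a cap whose angular radius has sine at most $1/16$. Hence
$${\mathbb P}\big(|U_my_0-x_0|\le2r_m\big)\le16^{1-m}.$$
Since $\sum_{m\ge2}2^m16^{1-m}<1$, with positive probability none of these events occurs, for any $m$ and any such center. We fix matrices $U_m$ with this property.

Let $g\in P^\circ$. By~(\ref{hP}), the point $R_m(g,Bg)=(U_mg,\,g|_{I_m})$ belongs to $R_mK_1^\circ$, so it is within distance $r_m$ of a center $(x_0,y_0)$. Then $|U_my_0-x_0|\le2r_m$, which forces $|y_0|<64r_m$. Thus $g|_{I_m}$ has norm at most $65r_m$. Summing the squares over $m$ gives $|g''|\le\rho$ with $\rho=C\Lambda\,\E h_{K_1^\circ}(G)/\sqrt d$. The bound on $\rho w$ now follows from~(\ref{MM}).
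\end{proof}

The second lemma is an approximate Carath\'eodory theorem for such projections.

\begin{lemma}\label{lem-sparse}
Suppose that $P$ satisfies~(\ref{rho-w}), and let $N=C_0(d+\rho w)$, where $C_0$ is a sufficiently large absolute constant. Let $g_i\in P^\circ$ and $\beta_i\in\R$ be finite families, and let $(t_i)$ be a probability vector with $\sum t_ig_i=0$. Then there is a probability vector $(t_i')$ with at most $N$ non-zero entries such that
$$\sum t_i'\beta_i=\sum t_i\beta_i,\qquad h_P\Big(-\sum t_i'g_i\Big)\le1.$$
\end{lemma}

We use Rothvoss's version~\cite[Lemma~9]{Ro} of the partial coloring lemma of Gluskin and Giannopoulos. It provides absolute constants $\delta,\varepsilon\in(0,1)$ with the following property. Let $H\subset\R^k$ be a subspace of codimension at most $\delta k$, and let ${\mathcal C}\subset H$ be a symmetric convex set whose Gaussian measure in $H$ is at least $e^{-\delta k}$. Then ${\mathcal C}\cap[-1,1]^k$ contains a point with at least $\varepsilon k$ coordinates equal to $\pm1$.

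\begin{proof}[{\bf Proof of Lemma~\ref{lem-sparse}}]
Put $\|g\|=\max(h_P(g),h_P(-g))$, so that $\E\|G\|\le2w$. We describe a step that shrinks the support of an arbitrary probability vector $t$ with $m>N$ non-zero entries.

Let $I$ index the $k=\lceil m/2\rceil$ smallest non-zero entries of $t$. Each of them is at most $2/m$. The operator
$$R:\R^I\to\R^n,\qquad Rx=\sum_{i\in I}x_it_ig_i'',$$
has squared Hilbert--Schmidt norm at most $4\rho^2/m$. Hence at most $\delta m/4\le\delta k/2$ of its singular values exceed $\sigma=4\rho/(m\sqrt\delta)$.

Let $H\subset\R^I$ consist of the vectors $x$ that are orthogonal to the corresponding singular vectors and satisfy
$$\sum x_it_i=0,\qquad\sum x_it_i\beta_i=0,\qquad\sum x_it_i(g_i-g_i'')=0.$$
These are at most $d+2$ further linear conditions. If $C_0$ is large, then $d+2\le\delta k/2$, so $H$ has codimension at most $\delta k$. On $H$ we have $Rx=\sum x_it_ig_i$, and the norm of $R|_H$ is at most $\sigma$. By~(\ref{gauss}) and Markov's inequality, the set ${\mathcal C}=\{x\in H:\|Rx\|\le4\sigma w\}$ has Gaussian measure at least $1/2\ge e^{-\delta k}$ in $H$.

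The partial coloring lemma, followed by a change of sign if necessary, gives $x\in{\mathcal C}\cap[-1,1]^I$ with at least $\varepsilon k/2$ coordinates equal to $-1$. Replace $t_i$ by $(1+x_i)t_i$ for $i\in I$. The result is a probability vector with at most $(1-\varepsilon/4)m$ non-zero entries. The sum $\sum t_i\beta_i$ is unchanged, and $\sum t_ig_i$ moves by at most $4\sigma w=16\rho w/(m\sqrt\delta)$ in the norm $\|\cdot\|$.

We repeat this step until at most $N$ non-zero entries remain. The successive values of $m$ decrease geometrically and exceed $N$. Thus the total displacement of $\sum t_ig_i$ is at most $C\rho w/N$, which is at most $1$ when $C_0$ is large.
\end{proof}

It remains to choose the origin.

\begin{proof}[{\bf Proof of Proposition~\ref{prop-position}}]
Put $K$ in the position given by Lemma~\ref{lem-projection}, with $d=1+\lceil(n\log^4(2n))^{2/3}\rceil$. The number $N$ in Lemma~\ref{lem-sparse} is then at most $Cn^{2/3}\log^{8/3}(2n)$. Write $c=\ehz(K)$. We claim that there is a point $o\in\R^n$ such that
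\begin{equation}\label{system}
\ip{g(\Xi)}{o}\le\ell_K(\Xi)-\sqrt{c\,|A(\Xi)|/N}\qquad\text{for every admissible path }\Xi.
\end{equation}

This is a system of linear inequalities in $o$. Straight segments from $0$ to $(0,g)$ contribute the inequalities $\ip go\le h_P(g)$, finitely many of which already confine $o$ to a compact set. So it is enough to solve every finite subsystem. By Farkas' lemma, we must show that for admissible paths $\Xi_i$ and numbers $t_i\ge0$ with $\sum t_ig(\Xi_i)=0$, one has
\begin{equation}\label{farkas}
\sum t_i\sqrt{c\,|A(\Xi_i)|/N}\le\sum t_i\,\ell_K(\Xi_i).
\end{equation}

The quantities $g$, $\ell_K$ and $\sqrt{|A|}$ are homogeneous of degree one under dilation of the path. We may thus assume that $\ell_K(\Xi_i)=1$ and $\sum t_i=1$. Reversing some of the paths, we may also assume that $A(\Xi_i)\ge0$. By~(\ref{closing}), the vectors $g_i=g(\Xi_i)$ lie in $P^\circ$. Apply Lemma~\ref{lem-sparse} with $\beta_i=\sqrt{A(\Xi_i)}$, and let $\Xi$ be the concatenation of the paths $t_i'\,\Xi_i$. Then $\ell_K(\Xi)=1$ and $h_P(-g(\Xi))\le1$. Since at most $N$ of the $t_i'$ are non-zero, the Cauchy--Schwarz inequality gives
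$$A(\Xi)=\sum(t_i'\beta_i)^2\ge\frac1N\Big(\sum t_i'\beta_i\Big)^2=\frac1N\Big(\sum t_i\beta_i\Big)^2.$$
On the other hand, $cA(\Xi)\le1$ by~(\ref{closing}). This proves~(\ref{farkas}), and hence the claim.

We have $o\in P$, and in fact $o\in{\rm int}\,P$. Otherwise $\ip go=h_P(g)$ for some $g\ne0$. The admissible path with increments $(g,0)$, $(0,sg)$, $(-g,0)$, where $s>0$, has action $s|g|^2$. For this path~(\ref{system}) reads
$$\sqrt{c\,s|g|^2/N}\le h_K(g,0)+h_K(-g,0),$$
which fails for large $s$.

Finally, choose $q_0$ with $(q_0,o)\in{\rm int}\,K$, and let $K'=K-(q_0,o)$. Every admissible path satisfies $\ell_{K'}(\Xi)=\ell_K(\Xi)-\ip{g(\Xi)}o$. Therefore~(\ref{system}) says precisely that $a(K')\ge c/N$.
\end{proof}

\section{Comparison with the Difference Body}\label{sec-linear}

To pass from~(\ref{main-ehz}) to~(\ref{main-J}) we need one more estimate. Its first inequality is the linear bound of~\cite{GO}. The second is an instance of the classical dyadic argument for triangular truncation (cf.~\cite{KP,CMM}).

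\begin{proposition}\label{prop-log}
For every convex body $K\subset\R^{2n}$,
$$\overline c(K)\le\frac1{\|J\|_{K-K}}\le C\log(2n)\,\ehz(K).$$
\end{proposition}

\begin{proof}[{\bf Proof of Proposition~\ref{prop-log}}]
Write $\beta=\|J\|_{K-K}$ and $Z=(K-K)^\circ$. There are two linear functionals in $Z$ whose Poisson bracket is $\beta$, and each of them maps $K$ into an interval of length $1$. So a linear symplectic image of $K$ projects into a rectangle of area $1/\beta$ in the $(q_1,p_1)$-plane. This gives the first inequality.

For the second, place the barycenter of $K$ at the origin, so that $-K\subset2nK$. Let $\Xi$ be a closed path, scaled and parametrized so that $h_K(\dot\Xi)\equiv1$. Then $\dot\Xi\in(2n+1)Z$. For a measurable set $E\subset[0,1]$ put $\xi(E)=\int_E\dot\Xi\,dt$. Since $-\xi(E)=\xi([0,1]\setminus E)$, we have $h_K(\xi(E))+h_K(-\xi(E))\le1$, that is, $\xi(E)\in Z$. Hence every signed sum of such vectors over disjoint sets lies in $2Z$.

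Now $2|A(\Xi)|=\big|\iint_{s<t}\omega(\dot\Xi(s),\dot\Xi(t))\,ds\,dt\big|$. Fix $j\ge0$, let $I$ run over the dyadic intervals of length $2^{-j}$, and denote the two halves of $I$ by $I^-$ and $I^+$. With independent random signs $\epsilon_I$, the pairs $(s,t)\in\bigcup_I I^-\times I^+$ contribute
$$\sum_I\omega\big(\xi(I^-),\xi(I^+)\big)=\E\omega\Big(\sum_I\epsilon_I\xi(I^-),\sum_I\epsilon_I\xi(I^+)\Big),$$
which is at most $4\beta$ in absolute value. We use this for $0\le j<k$, where $k=\lceil2\log_2(2n+1)\rceil$. The remaining pairs form a set of measure $2^{-k-1}$, and contribute at most $2^{-k-1}(2n+1)^2\beta\le\beta/2$. Thus $|A(\Xi)|\le(2k+\frac14)\beta$, and~(\ref{clarke}) yields $1/\beta\le(8k+1)\ehz(K)$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm-main}}]
Both $\underline c$ and $\ehz$ are invariant under affine symplectic maps, so Propositions~\ref{prop-chord} and~\ref{prop-position} give~(\ref{main-ehz}). Combining this with Proposition~\ref{prop-log}, we obtain
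$$\overline c(K)\le\frac1{\|J\|_{K-K}}\le Cn^{2/3}\log^{11/3}(2n)\,\underline c(K).$$
This implies~(\ref{main-J}), and with it Theorem~\ref{thm-weak}.
\end{proof}

\end{document}
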